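\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Integrable geodesic flows in arbitrary genus]{Smoothly integrable
geodesic flows on surfaces of arbitrary genus \\
{\it Flots g\'eod\'esiques int\'egrables sur les surfaces de genre quelconque}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed surface, in particular every surface of genus at
least two, carries a $C^\infty$ Riemannian metric whose geodesic flow has a
$C^\infty$ first integral independent of the energy on an open dense set. Thus
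Kozlov's topological obstruction to analytic integrability disappears in the
smooth category. We also show that these integrable flows have positive entropy
with respect to the Liouville measure.

\vspace{5mm}

\noindent {\sc R\'esum\'e}. Toute surface ferm\'ee, en particulier de genre au
moins deux, porte une m\'etrique riemannienne $C^\infty$ dont le flot
g\'eod\'esique admet une int\'egrale premi\`ere $C^\infty$, ind\'ependante de
l'\'energie sur un ouvert dense. L'obstruction de Kozlov dispara\^it donc en
classe $C^\infty$. Ces flots sont de plus d'entropie positive pour la mesure de
Liouville.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the topology of the surfaces which carry an integrable
geodesic flow. Let $M$ be a closed Riemannian surface and let $H=\frac12|p|^2$
be the kinetic energy on $T^*M$. We call the geodesic flow {\it integrable} if
there is a smooth ($C^\infty$) function $F$ on $T^*M$ such that
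\begin{equation}\label{eqn:integrable}
\{H,F\}=0,\qquad dH\wedge dF\neq0\ \hbox{ on an open dense set.}
\end{equation}

The classical examples of Clairaut, Jacobi and Liouville live on the sphere, on
the torus and on their quotients. In 1979 Kozlov \cite{Kozlov} gave the reason:
a real analytic geodesic flow on a surface of negative Euler characteristic has
no additional analytic integral. Kolokoltsov \cite{Kol} excluded integrals
which are polynomial in the momenta. Taimanov \cite{Tai} replaced analyticity by
a finiteness condition on the singular set and extended the obstruction to all
dimensions. Paternain \cite{Pat} related integrability to the vanishing of the
topological entropy, and Liu, Liu and Zhang \cite{LLZ} have recently proved that
analytically integrable geodesic flows have zero entropy.

Smooth integrals behave differently. Butler \cite{But} found integrable geodesic
flows on nilmanifolds which violate Taimanov's conditions, and Bolsinov and
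Taimanov \cite{BT} found one with positive topological entropy. These examples
are locally homogeneous and have dimension at least three. To our knowledge,
Kozlov's original setting has remained open in the smooth category: {\it does a
surface of genus at least two carry a Riemannian metric with an integrable
geodesic flow?} (See \cite{BJ}, \cite[\S10.2]{BM} and \cite[\S3]{BMMT} for this
circle of problems.) One easily gets a nonconstant integral by attaching a piece
of a surface of revolution. But the topology forces a chaotic region, and this
region has to be made nowhere dense.

We answer the question in the affirmative. Our construction resembles a mechanism
which Miranda and Zung used in \cite[Appendix]{MZ} to separate smooth from
analytic normal forms. They alter an integrable system in a sequence of regions
which accumulate, in a flat way, on a singular orbit. In each region they first
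prescribe the frequencies so as to create a resonance, and then they plant in it
an integrable model with one degree of freedom and hyperbolic points. We perform
two analogous steps next to a flat closed geodesic, but in a chaotic flow. The
resonances are tuned so that each planted model travels through a prescribed
open set of the phase space, while everything outside the models stays
hyperbolic. The process can therefore be repeated until the models are dense. As
in \cite[\S3]{MZ}, local symplectic maps are handled by writing them as time-one
maps of Hamiltonians.

\section{Preliminaries and statement of the main result}

\subsection{Regular vectors}

A vector $v$ in the unit tangent bundle $SM$ will be called {\it regular} if
$dF(v)\ne0$ for some smooth first integral $F$ on $SM$. The regular vectors form
an open invariant set.

\begin{lemma}\label{lem:baire}
If the regular vectors are dense, then the geodesic flow is integrable.
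\end{lemma}

\begin{proof}
The smooth first integrals on $SM$ form a Fr\'echet space. If $v$ is regular,
those with $dF(v)\neq0$ form an open dense subset of it. By Baire's theorem,
some $F$ has $dF\ne0$ on a countable dense set. Then $e^{-1/|p|}F(p/|p|)$
satisfies (\ref{eqn:integrable}).
\end{proof}

\subsection{The model surface}

Let $M_0$ be the closed connected surface $M$ with four open discs removed, and
let $\Gamma_1,\dots,\Gamma_4$ be its boundary circles. We give $M_0$ a
hyperbolic metric with geodesic boundary. An orthogeodesic is a geodesic arc
which is perpendicular to the boundary at both ends. We require:
\begin{itemize}
\item[(a)] there are orthogeodesics $e_1$ from $\Gamma_1$ to $\Gamma_2$ and
$e_2$ from $\Gamma_2$ to $\Gamma_3$ of the same length $d\le1$, and all other
orthogeodesics have length at least $2d$;
\item[(b)] the feet of $e_1$ and $e_2$ on $\Gamma_2$ are neither equal nor
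antipodal.
\end{itemize}
To obtain this, cut $M_0$ into right-angled hexagons along disjoint arcs which
include $e_1$, $e_2$ and an arc $e_3$ from $\Gamma_2$ to $\Gamma_4$. The lengths
of the arcs can be prescribed freely. Give $e_1,e_2$ a small length $d$ and the
other arcs lengths close to $1$. Then (a) follows from the collar lemma in the
double of $M_0$ (see \cite{Buser}). The two feet divide $\Gamma_2$ into two
arcs. The difference of their lengths is an analytic function of the length of
$e_3$, which is unbounded as $e_3$ shrinks. So (b) holds after a slight change
of $e_3$.

Each $\Gamma_i$ has a collar with metric $dx^2+r^2d\theta^2$, where
$r=\cosh x\in[1,r_0]$ and $\theta\in\bbR/\ell_i\bbZ$. We replace this collar by
a disc of revolution, called an {\it end}, which depends on a small parameter
$\varepsilon$. In the end, $r$ first decreases from $r_0$ to $1$, and the circle
$r=1$ is a closed geodesic called the {\it neck}. On this part the metric is
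$m(r)^2dr^2+r^2d\theta^2$ with
$$m(r)=(r^2-1)^{-1/2}+\mu_0(r),$$
where $\mu_0\geq0$ is nonincreasing, vanishes for $r\ge1+\varepsilon$ and has
integral at most $\varepsilon$. Beyond the neck lies the {\it bulb}. There $r$
increases along a zone of width at most $\varepsilon$, which ends at the equator
of a round hemisphere. The metric is round also in a neighborhood of this
equator, so the bulb contains a round sphere minus a cap which is smaller than a
hemisphere. Finally we require that, on both sides of the neck and close to it,
\begin{equation}\label{eqn:flat}
r=1+e^{-1/|x|},\qquad\hbox{that is,}\qquad m(r)=\frac1{(r-1)\log^2(r-1)},
\end{equation}
where $x$ is the signed distance to the neck. We use the same $\mu_0$ in the four
ends, and we keep the names $\Gamma_i$ for the necks. This gives a smooth metric
on $M$. The complement of the ends is its {\it hyperbolic part}.

\subsection{Passages}

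A {\it passage} is a visit of a geodesic to an end, from an {\it entry} to an
{\it exit} through the circle $r=r_0$. Let $c=r^2\dot\theta$ be its Clairaut
integral. The {\it sign} of the passage is the sign of $c$, and its {\it level}
is
$$E=\frac{|c|-1}{2\sinh^2(d/2)}.$$
If $E>0$ the geodesic turns back before the neck. If $E<0$ it goes around the
bulb and comes back. Entries of level $0$ are forward asymptotic to the neck, and
exits of level $0$ are backward asymptotic to it. We write $W^s$ and $W^u$ for
the unions of their orbits.

Continue the geodesic before its entry and after its exit in the complete funnel
$dx^2+\cosh^2x\,d\theta^2$. Then $\theta$ has two limits. Multiplied by the sign
of the passage, they are the {\it phases} $\theta^-$ and $\theta^+$. For each
neck and each sign, $(E,\theta^-)$ are coordinates on the entries and
$(E,\theta^+)$ are coordinates on the exits. The flow preserves
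$dE\wedge d\theta^\pm$. A passage acts by $\theta^+=\theta^-+T(E)$, where
$$T=\log\frac{|c|+1}{\big||c|-1\big|}+\Delta\ \ (E>0),\qquad
T=\log\frac{|c|+1}{\big||c|-1\big|}+\frac{\ell_i}2+\Delta\ \ (E<0).$$
The term $\Delta$ comes from the length which was added to the collar and to the
hemisphere. By Clairaut's relation,
$$\Delta=2\int_0^\infty\frac{\mu_0(|c|\cosh t)}{\cosh t}\,dt\ \ (E>0),\qquad
\Delta=2\int\frac{|c|\,dx}{r\sqrt{r^2-c^2}}\ \ (E<0),$$
the last integral being taken over the added length. So $\Delta$ decreases in the
first case and increases in the second, as the logarithm does. Hence, for small
$|E|$,
\begin{equation}\label{eqn:twist}
|T'(E)|\geq\frac1{2|E|}.
\end{equation}
Away from $E=0$, the function $\Delta$ tends to $0$ with all its derivatives as
$\varepsilon\to0$. For fixed $\varepsilon$ and $E\to0^+$, formula
(\ref{eqn:flat}) gives
\begin{equation}\label{eqn:symbol}
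|T^{(k)}(E)|\asymp E^{1/2-k}\,m(|c|)\asymp E^{-1/2-k}\log^{-2}E .
\end{equation}

We will modify the model in two ways. The following two propositions are proved
in the Appendix.

\begin{prop}\label{prop:abel}
Let constants $A_k$, $k\ge0$, be given and let $\eta>0$ be small enough. Let
$(E_n)_{n\geq1}$ be a finite or infinite sequence with $E_1$ small enough and
$0<E_{n+1}\le E_n/10$. Let $h_n$ be smooth functions supported in
$|E-E_n|\le\eta E_n$ such that
\begin{equation}\label{eqn:hn}
|h_n^{(k)}|\le A_k\,|T'(E_n)|\,(\eta E_n)^{1-k}\qquad(k\geq0).
\end{equation}
Then the metric can be changed near a neck into another smooth metric of
revolution, with $r$ still monotone on both sides, so that $T$ is replaced by
$T+\sum h_n$. The maps which the geodesics with $E<0$ induce between the circle
$r=r_0$ and the round part of the bulb do not change.
\end{prop}

We identify an oriented great circle of $S^2$ with its pole $\nu\in S^2$.

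\begin{prop}\label{prop:funk}
Let $D\subset S^2$ be a closed cap smaller than a hemisphere, and let $\nu_*$ be
a great circle which meets its interior. There are an arbitrarily small disc
$\cD$ around $\nu_*$ and a $C^\infty$ neighborhood $\mathcal U$ of the identity
with the following property. For every area-preserving $\psi\in\mathcal U$ with
compact support in $\cD$, there is a smooth Riemannian metric on $S^2$, round
near $D$, such that:
\begin{enumerate}
\item a geodesic which leaves $D$ along the great circle $\nu$ next enters $D$
along $\psi(\nu)$ if $\nu\in\cD$, along $-\psi^{-1}(-\nu)$ if $-\nu\in\cD$, and
along $\nu$ otherwise;
\item the geodesics which miss $D$ are closed, and their lifts to the unit
tangent bundle are the fibers of a smooth circle bundle.
\end{enumerate}
\end{prop}

Our main result is the following.

\begin{thm}\label{thm:main}
Every closed connected surface, orientable or not, carries a smooth Riemannian
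metric whose geodesic flow is integrable in the sense of (\ref{eqn:integrable}).
The metric can be chosen so that the flow has positive entropy with respect to
the Liouville measure.
\end{thm}

Remarks.

1) By \cite{Kozlov,Kol,Tai}, when $\chi(M)<0$ the system cannot be analytic, the
integral cannot be polynomial in the momenta, and its singular set cannot be
geometrically simple.

2) Some authors, including those of \cite{MZ}, ask for independence almost
everywhere rather than on an open dense set. Our examples do not have this
stronger property, since they have positive Liouville entropy. We do not know
whether it can be achieved in genus at least two.

3) The Liouville entropy of the example of \cite{BT} is zero. The last assertion
of the theorem seems to be new even for the sphere and the torus.

4) Single integrable islands inside a hyperbolic area-preserving map go back to
Przytycki \cite{Prz}; see also Liverani \cite{Liv} and Berger and Turaev
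\cite{BerT}. Here we need a dense family of them, each one created by a
$C^\infty$-small change. The three-term equations of Section 4 are of the kind
used in the anti-integrable limit of Aubry and Abramovici \cite{AA}.

5) Caps of revolution attached to a negatively curved surface were used by Donnay
\cite{Don} and by Burns and Gerber \cite{BG}. Proposition \ref{prop:abel} uses
the odd deformations which are familiar from Zoll surfaces of revolution
\cite{Besse}. Proposition \ref{prop:funk} follows the Nash--Moser approach to the
Funk transform of Guillemin \cite{Gui} and of Ambrozio, Marques and Neves
\cite{AMN}. Conformal perturbations of the round sphere with positive Liouville
entropy were recently constructed in \cite{PLE}.

\vspace{3mm}

Here is the plan of what follows. In Section 3 we open a degenerate fixed point
into an integrable island without losing hyperbolicity outside. In Section 4 we
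create such fixed points along orbits which visit prescribed open sets, and we
prove the theorem. The Appendix realizes the required modifications by
Riemannian metrics.

\section{The case of a fixed point}

In this section we work in the plane, with coordinates $z=(x,y)$. The slope of a
line is $dy/dx$, and $\varphi_G$ is the time-one map of a Hamiltonian $G$. Put
$P_\lambda(x,y)=(x,y+\lambda x^3)$ and $S_t(x,y)=(x+ty,y)$. Fix $b>0$, a sign
$\sigma=\pm1$ and a closed disc $\cB$ centered at $0$, and let
\begin{equation}\label{eqn:model}
\Phi=S_{1/b}\circ P_1\circ S_{1/\sqrt2}\circ P_4\circ S_{1/\sqrt2}\circ P_1 .
\end{equation}

\begin{prop}\label{prop:eye}
Let $f$ be a smooth area-preserving map, defined near $\cB$ and sufficiently
$C^4$-close to $\sigma\Phi$. Assume that $f(0)=0$ and
${\rm tr}\,Df(0)=2\sigma$. If $\sigma=1$, assume also that
\begin{equation}\label{eqn:res}
\det\big(e,D^2f(0)(e,e)\big)=0
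\end{equation}
for an eigenvector $e$ of $Df(0)$. Then there is an area-preserving map
$\tilde f$, arbitrarily $C^\infty$-close to $f$ and equal to $f$ outside an
arbitrarily small neighborhood of $0$, and there is a closed topological disc $I$
in this neighborhood, such that:
\begin{enumerate}
\item $I$ is invariant, and the points at which some smooth invariant function,
compactly supported in the interior of $I$, has nonzero differential are dense
in $I$;
\item along any orbit in $\cB\setminus I$, the map $D\tilde f^k$ sends the slopes
in $[b/2,3b/2]$ to slopes in $[-b,3b]$;
\item along an infinite forward or backward orbit in $\cB\setminus I$, the length
of the image interval of slopes tends to $0$ as $k\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
The linear part of $\sigma\Phi$ is $A=\sigma S_a$, where $a=\sqrt2+1/b$. We use
the following fact repeatedly.

$(*)$ On homogeneous polynomials of degree $k$, the operator
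$G\mapsto G\circ A-G$ is onto if $\sigma^k=-1$. If $\sigma^k=1$, its image
consists of the multiples of $y$.

All our changes of coordinates will be symplectic and $C^1$-close to the
identity.

\vspace{2mm}
{\it Step 1. Positivity.} Say that a matrix function on $\cB$ is {\it positive}
if, for some $\kappa>0$, its lower left entry is at least $\kappa|z|^2$ and its
other entries are at least $\kappa$. The factors of (\ref{eqn:model}) have
differentials with nonnegative entries and unit diagonal. The first two maps
$P_\lambda$ are applied at abscissas which together determine $z$. Hence $D\Phi$
is positive. Because of the last factor, it sends the slopes in $[0,\infty]$ into
$[0,b]$.

After a linear change of coordinates we have $Df(0)=A$. By $(*)$ and
(\ref{eqn:res}), the time-one map of a small cubic Hamiltonian removes the
quadratic terms of $f$. Now $f-\sigma\Phi$ is $C^3$-small and has a zero $2$-jet
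at $0$, so $|Df-\sigma D\Phi|$ is at most a small multiple of $|z|^2$. Therefore
$\sigma Df$ is positive.

\vspace{2mm}
{\it Step 2. The normal form.} By $(*)$, induction on the degree and Borel's
theorem, there are smooth functions $G=O(|z|^4)$ and $U(x)=O(x^4)$, with $U$ even
if $\sigma=-1$, such that $f'=\varphi_G^{-1}f\varphi_G$ has the same Taylor
series as $\sigma\varphi_L$, where
$$L=\tfrac a2y^2-U(x),\qquad\dot x=ay,\quad\dot y=U'(x).$$
On the line $y=0$, the second components of $f$ and $f'$ have the same cubic
term. By Step 1 it follows that $U=\xi^4$, where $\xi(x)$ is a smooth local
coordinate, odd if $\sigma=-1$. The lower left entry of $\sigma Df'$ equals
$\int_0^1U''(x+aty)\,dt+O(|z|^3)$, so $\sigma Df'$ is positive near $0$.

Given $\delta>0$, choose a function $0\le\chi\le1$, equal to $1$ near $0$ and
supported in $|z|\le\delta$, such that $|z|^k|D^k\chi|\le\delta$ for
$k=1,2,3$. A slowly varying function of $\log|z|$ will do. Then
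$$D\big(\varphi_{\chi G}^{-1}f\varphi_{\chi G}\big)
=(1-\chi)\,Df+\chi\,Df'+O(\delta|z|^2).$$
For small $\delta$ we thus get coordinates in which $\sigma Df$ is positive on
$\cB$ and $f$ is infinitely tangent to $\sigma\varphi_L$ at $0$. Cut off the flat
generating function of $(\sigma\varphi_L)^{-1}f$ in a small ball. This changes
$f$ by a $C^\infty$-small amount and changes $Df$ by $o(|z|^2)$. So we may assume
that $f=\sigma\varphi_L$ near $0$, and that $\sigma Df$ is still positive.

\vspace{2mm}
{\it Step 3. The island.} Let $U_\epsilon=(\xi^2-\epsilon^2)^2$ and
$L_\epsilon=L+\chi_1\cdot(U-U_\epsilon)$. Here $\chi_1$ is a fixed even bump
function, equal to $1$ on a ball $\cB_2$ and supported well inside the region
where $f=\sigma\varphi_L$. Let $\tilde f=\sigma\varphi_{L_\epsilon}$ in that
region and $\tilde f=f$ elsewhere. Then $\tilde f\to f$ as $\epsilon\to0$. The
set
$$I=\{|\xi|\le\epsilon,\ \tfrac a2y^2\le U_\epsilon\}$$
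is bounded by two connections between the saddles $\xi=\pm\epsilon$, $y=0$.
Functions of $L_\epsilon$ give (1).

\vspace{2mm}
{\it Step 4. Cones.} For $z\notin I$ put $s(z)=U_\epsilon'(x)/(ay)$ if
$z\in\cB_2$ and $|\xi|<\epsilon$, and $s(z)=0$ otherwise. Since
$\frac a2y^2>U_\epsilon$ in the first case, we have $s=O(\epsilon)$. We claim
that the field of intervals of slopes $[s(z),\infty]$ is forward invariant.

Let $\cB_1$ be a smaller ball, independent of $\epsilon$, whose points stay in
$\cB_2$ for unit time under the flow of $L_\epsilon$. Along this flow a slope $u$
satisfies $\dot u=U_\epsilon''-au^2$. The function $s$ is continuous along the
flow lines outside $I$. It solves the same equation where $|\xi|<\epsilon$,
because there it is the slope of the flow line. It is a subsolution where
$|\xi|\geq\epsilon$, because there $U''_\epsilon>0$. This proves the claim in
$\cB_1$. Outside $\cB_1$, all the entries of $\sigma D\tilde f$ are bounded below
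independently of $\epsilon$. So for small $\epsilon$ the interval is mapped into
the next one with a uniform margin.

The image intervals lie in $[-O(\epsilon),2b]$, which gives (2). An infinite
orbit in $\cB\setminus I$ either visits $\cB\setminus\cB_1$ infinitely often, or
tends to a saddle along a separatrix in $|\xi|>\epsilon$. In both cases
infinitely many iterates map the interval into the next one with a uniform
margin. They contract the projective metrics of the intervals uniformly, and
this gives (3).
\end{proof}

\section{The general case}

\subsection{Loops and links}

Consider an orbit segment from an exit $(E,\theta^+)$ to an entry
$(E',\theta^-)$. We call it {\it transverse} if $(E,E')$ are coordinates on the
nearby segments. Since the flow preserves area, we can then write
\begin{equation}\label{eqn:coef}
d\theta^+=\alpha\,dE+b\,dE',\qquad d\theta^-=-b\,dE-\alpha'\,dE',\qquad b\ne0 .
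\end{equation}
We call $(\alpha,b,\alpha')$ its {\it coefficients}. Reversing the segment
exchanges $\alpha$ and $\alpha'$. A {\it loop} is a segment with $E=E'=0$.

Let $N$ be the closed hyperbolic surface obtained from $M_0$ by identifying
antipodal points on each $\Gamma_i$. The passages of its geodesic flow are given
by the formulas of \S2.3 with $\Delta=0$. A loop of $N$ lifts to a geodesic
joining endpoints of two disjoint lifts of necks, at some distance $d'$ from each
other. The phase $\theta^+$ depends only on the forward endpoint, and $\theta^-$
only on the backward one. So $\alpha=\alpha'=0$, and different loops which end
(or start) at the same neck with the same sign have different phases there.

To compute $b$, take the two lifts to be the half-circles of radii $1$ and
$e^{d'}$ in the upper half-plane. The geodesic from $-1$ to $e^{d'}$ and its
mirror image give $b=\sinh^2(d/2)/\sinh^2(d'/2)$. The geodesics from $\pm1$ to
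$\pm e^{d'}$ give $|b|=\sinh^2(d/2)/\cosh^2(d'/2)$. By (a), either $d'=d$ or
$d'\geq2d$. So there are eight {\it strong} loops with $b=1$, which lie in $M_0$
and cross $e_1$ or $e_2$, and all other loops of $N$ have $|b|\le1/4$. Near a
strong loop,
\begin{equation}\label{eqn:strong}
\theta^+=Q+\tau_0+\phi(E',E),\qquad\theta^-=Q'-\tau_0-\phi(E,E').
\end{equation}
Here $Q$ and $Q'$ are the positions of the feet of $e_1$ or $e_2$, multiplied by
the signs of the passages, and $\tau_0=\log\coth(d/2)$. The function $\phi$ is
the same for the eight loops, with $\phi(0,0)=0$ and $\partial_1\phi(0,0)=1$.

We now fix finitely many loops of $N$. First, let $L_1$ be the strong loop from
$\Gamma_1$ to $\Gamma_2$, and $L_2$ the one from $\Gamma_2$ to $\Gamma_3$, whose
sign at $\Gamma_2$ is positive. Let $\delta_0$ be the oriented distance on
$\Gamma_2$ from the foot of $e_1$ to that of $e_2$. By (b), the numbers
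$0,\delta_0,-\delta_0$ are distinct modulo $\ell_2$. Next, from each neck and
sign to each neck and sign we fix a {\it direct} loop, which lies in $M_0$ and is
not strong. Finally we fix a loop $L_*$ which crosses $\Gamma_4$.

Choose $K>1$ with $\frac12\log K>1+\max\ell_i$. Then choose a small $E_*>0$, put
$E_0=E_*/(2K)$, and choose $\varepsilon$ small in terms of $E_*$. A passage is
{\it deep} if $|E|\le E_*$. A {\it link} is an orbit segment between two
consecutive deep passages. We take $E_*$ so small that each of the above loops,
and each strong loop, extends to a family of links parametrized by
$(E,E')\in[-E_*,E_*]^2$. The links in the families of the strong loops are
called {\it strong}.

Cut off $\Delta$ for $|E|<2E_0$, and spread the remaining rotation over a thin
flow box along the necks. We obtain an {\it auxiliary flow} on $SN$. It has the
same passages as the model when $|E|\geq2E_0$, and it tends to the geodesic flow
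of $N$ in the $C^1$ topology as $\varepsilon\to0$.

\begin{lemma}\label{lem:links}
If $E_*$ and then $\varepsilon$ are small enough, the auxiliary flow is a
transitive Anosov flow, whose stable direction satisfies
$|d\theta^+|\le0.01|dE|$ at deep exits. Every link of the model is transverse,
with $|\alpha|,|\alpha'|\le0.01$ and $|b|\le1.01$. If it is not strong, then
$|b|\le0.26$.
\end{lemma}

\begin{proof}
By structural stability \cite{KH}, the auxiliary flow is a transitive Anosov flow
whose splitting is close to that of $N$. At a deep exit, $\{d\theta^+=0\}$ is the
stable direction of $N$, and $\{dE=0\}$ is close to the unstable direction. At a
deep entry, $\{d\theta^-=0\}$ is the unstable direction, and $\{dE=0\}$ is close
to the stable one. Hence there is a time $t_0$, independent of $E_*$ and
$\varepsilon$ once they are small, such that the three coefficients of any link
longer than $t_0$ are at most $0.01$ in absolute value. By compactness, the
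remaining links and their coefficients are close to loops of $N$ and their
coefficients.
\end{proof}

The loop $L_*$ persists in the model. In the bulb of $\Gamma_4$ it follows a
great circle $\nu_*$. We fix a cap $D$, smaller than a hemisphere, whose interior
contains the cap missing from this bulb. We take $\cD$ and $\mathcal U$ from
Proposition \ref{prop:funk}, with $\cD$ so small that all its circles have
$|c|<1$.

\subsection{Windows}

Let $E_n>0$ be small, and put $M_n=|T'(E_n)|$ and $w=\eta E_n/\sqrt{M_n}$. Take
numbers $C\in[1.412,2]$ and $|C'|\le0.01$. Take also any $\tau$ modulo $\ell_i$,
represented within $\ell_i$ of $T(E_n)$. A {\it window} at level $E_n$ replaces
$T$ by $\chi(s)R+(1-\chi(s))T$, where $s=(E-E_n)/(\eta E_n)$ and
\begin{equation}\label{eqn:window}
R(E_n+wx)=\tau-w\,(Cx+C'x^2+x^3).
\end{equation}
Here $\chi$ is a fixed even function, nonincreasing in $|s|$, equal to $1$ for
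$|s|\le1/4$ and to $0$ for $|s|\geq1/2$.

By (\ref{eqn:symbol}), $E_nM_n\to\infty$ as $E_n\to0$, and the change of $T$
satisfies (\ref{eqn:hn}) with constants $A_k$ independent of $\eta$. After
subtracting $T(E_n)$ and dividing by $-\eta E_nM_n$, the new function equals
$\chi s^3+(1-\chi)s+O(\eta)+o(1)$ in the $C^1$ topology. The derivative of the
main term is at least $3/16$ for $1/4\le|s|\le1$. We fix $\eta\le0.01$ so small
that the error is negligible there and that Proposition \ref{prop:abel} applies.

From now on $T$ denotes the modified function. Together with (\ref{eqn:twist}),
the above shows that every deep passage has $|T'|\geq1.41$. We call a deep
passage {\it special} if $|T'|\le10$. It then lies in a window, with $|x|\le2$ in
(\ref{eqn:window}).

\subsection{Systems of order $n$}

A {\it system of order $n$} is the geodesic flow obtained from the model by the
following modifications, for $1\le j\le n$. We make one window at level $E_j$ on
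each of $\Gamma_1,\Gamma_2,\Gamma_3$. We also choose maps $\psi_j$ with disjoint
supports in $\cD$ and with product in $\mathcal U$, and we insert this product in
the bulb of $\Gamma_4$ by Proposition \ref{prop:funk}. These data must satisfy
five conditions. The first one is:

\begin{itemize}
\item[(P1)] $E_j\le E_{j-1}/(10K)$. On $\Gamma_2$ the window has
$\tau=\delta_0+2\tau_0+2\phi(E_j,E_j)$. On $\Gamma_1$, $\tau$ is within $O(E_*)$
of the exit phase of $L_1$ minus the entry phase of a direct loop. On $\Gamma_3$,
it is within $O(E_*)$ of the exit phase of a direct loop minus the entry phase of
$L_2$. In both cases the direct loop has the same sign at that neck as $L_1$ or
$L_2$.
\end{itemize}

A {\it chain} consists of three consecutive deep passages which are special and
are joined by two strong links.

\begin{lemma}\label{lem:chain}
Assume (P1), with $E_*$ and the $E_j$ small enough. Then the three passages of a
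chain lie in windows with the same index $j$. Its links follow $L_1$ and $L_2$,
or else the reversed chain has this property.
\end{lemma}

\begin{proof}
Let $E^-,E,E^+$ be the three levels. By (\ref{eqn:strong}), the middle passage
satisfies
$$T(E)=Q_{\rm out}-Q_{\rm in}+2\tau_0+\phi(E^-,E)+\phi(E^+,E)\pmod{\ell_i},$$
and $T(E)=\tau+O(w)$. On $\Gamma_1$ and $\Gamma_3$ there is only one foot, so we
would have $\tau=2\tau_0+O(E_*)$. This contradicts (P1), because the phases of
the direct loops differ from those of the strong loops. So the middle passage is
on $\Gamma_2$. There $Q_{\rm out}-Q_{\rm in}\in\{0,\pm\delta_0\}$, and (P1)
forces the value $\delta_0$. This value occurs only for $L_1,L_2$ and for their
reversals.

If the middle window has index $j$, we are left with
$$\phi(E^-,E_j)+\phi(E^+,E_j)=2\phi(E_j,E_j)+O(w).$$
Here $\partial_1\phi$ is close to $1$ and $w\ll E_j$. If one of $E^\pm$ belongs
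to a window of index less than $j$, the left side is too large. If neither does,
and one belongs to a window of index greater than $j$, the left side is too
small.
\end{proof}

The remaining conditions are as follows.

\begin{itemize}
\item[(P2)] Every chain of index $j$ is immediately preceded and followed by
orbit segments of bounded duration, called {\it long segments} of index $j$. Each
of them joins two passages through windows of index $j$, and all its intermediate
passages have $|E|>2KE_j$. An orbit can meet the support of $\psi_j$, or its
reversal, only inside such a segment.
\end{itemize}
An {\it excursion} of index $j$ is a maximal orbit segment, finite or infinite,
made alternately of long segments and chains of index $j$.
\begin{itemize}
\item[(P3)] There is a compact invariant solid torus, filled by excursions of
index $j$, in which the regular vectors are dense. The integrals which make them
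regular are supported in it. This torus and its reversal are the {\it islands} of
index $j$.
\item[(P4)] Outside the islands, every finite piece of an excursion which begins
and ends with a long segment is transverse, with
$|\alpha|,|b|,|\alpha'|\le0.01$. Along an infinite excursion, $b\to0$ as the
piece grows.
\item[(P5)] The exits of the deep passages which are special of index $j$, or
belong to an excursion of index $j$, occupy at most a fraction $2^{-j-1}$ of the
area of all deep exits.
\end{itemize}

By (P1) and (P2), an excursion contains no passage through a window of larger
index. Hence two different excursions on the same orbit either have at most an
end passage in common, or one lies inside a long segment of the other. We call a
deep passage {\it exposed} if it is not an intermediate passage of a long
segment. Entries and exits of level $0$ count as exposed. Being exposed is an
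open condition among deep passages. The links which are not inside a long segment
are links of the model, so Lemma \ref{lem:links} applies to them.

\begin{lemma}\label{lem:cone}
In a system of order $n$, take an orbit outside the islands and a nonzero tangent
vector with $|d\theta^+|\geq7|dE|$ at the exit of an exposed passage. At the
later exposed passages, its images satisfy:
\begin{enumerate}
\item $dE\ne0$ and $|d\theta^-|\le2.1|dE|$;
\item $|d\theta^+|\geq0.5|dE|$, unless the passage ends a chain;
\item if the passage is not special, then $|d\theta^+|\geq7|dE|$ and
$|d\theta^+|$ is at least twice its initial value;
\item $|dE|\to\infty$, if there are infinitely many such passages.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard each outermost excursion as a single link, which is not strong. If we
start inside an excursion, do this with the part of it which begins at the next
long segment. By Lemma \ref{lem:links} and (P4), all links now satisfy the
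estimates of Lemma \ref{lem:links}. Moreover no chain is left after the initial
passage.

Put $p=|d\theta^-/dE|$ at an entry and $q=|d\theta^+/dE|$ at an exit. Across a
passage, $q\geq|T'|-p$. Across a link, (\ref{eqn:coef}) gives
$$p'\le0.01+\frac{b^2}{q-0.01},\qquad
\frac{|dE'|}{|dE|}\geq\frac{q-0.01}{|b|}.$$
These inequalities yield the following table.
$$\begin{array}{l|l|l|l}
\hbox{exit}&\hbox{link}&\hbox{next entry}&|dE'|/|dE|\\ \hline
q\geq7&\hbox{any}&p'\le0.25&\geq6.9\\
q\geq0.5&\hbox{not strong}&p'\le0.25&\geq1.8\\
q\geq1.16&\hbox{strong}&p'\le0.9&\geq1.1\\
q\geq0.5&\hbox{strong}&p'\le2.1&\geq0.48
\end{array}$$
A special passage has $q\geq1.16$ if $p\le0.25$, and $q\geq0.5$ if $p\le0.9$. A
passage which is not special has $q\geq7.9$ if $p\le2.1$. The last line of the
table is needed only after two special passages joined by a strong link. The next
passage is then not special, since no chain is left. So the estimates propagate,
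and the factor $0.48$ is always followed by a factor $6.9$. This proves (1), (2)
and (4) for the passages which we have kept. For (3), note that the first link
gives $|dE'|\geq0.98|d\theta^+|$, and that $0.98\cdot0.48\cdot7.9>2$.

For a chain inside an outermost excursion, apply the second line of the table to
the piece of the excursion which ends at the first passage of the chain. Then
apply the last two lines to the links of the chain. If the excursion is infinite,
(4) follows from $b\to0$.
\end{proof}

\begin{lemma}\label{lem:growth}
In a system of order $n$, let $J$ be a compact arc of exits of exposed passages.
Assume that $E$ is constant on $J$ and that $J$ misses the islands. Then $J$
meets $W^s$.
\end{lemma}

\begin{proof}
Suppose not. Call an arc {\it derived} if it is the image of a subarc of $J$ at
the exit of a deep passage, reached at a time which depends continuously on the
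point. Let $k\in\{0,\dots,n\}$ be the least index for which some derived arc $J'$
has no later passage with $|E|\le2E_k$. If there is no such index, put $k=n+1$
and $J'=J$.

Suppose that $k=0$. Then $J'$ meets no further window and no further excursion,
so it follows the auxiliary flow forever. By Lemmas \ref{lem:links} and
\ref{lem:cone}(2), it is transverse to the stable foliation of that flow. The
stable manifolds of the necks are dense for the auxiliary flow, so $J'$ meets one
of them. This is a contradiction.

So $k\geq1$. No excursion of index at least $k$ occurs after $J'$. By (P2), every
later passage with $|E|\le2KE_{k-1}$ is therefore exposed. By the minimality of
$k$, some point of $J'$ makes a later passage with $|E|\le2E_{k-1}$. We claim
that this passage continues over the whole of $J'$, with $|E|<2KE_{k-1}$.

Continue it along $J'$ for as long as this inequality holds. By Lemma
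\ref{lem:cone}(1), $E$ is strictly monotone and $\theta^-$ has bounded variation.
By the first variation formula, the differential of the time of entry is
$c\,d\theta$ up to a fixed smooth term, so this time stays bounded. The level
cannot reach $0$, since $J$ misses $W^s$. If $|E|$ reached $2KE_{k-1}$, it would
run through $[2E_{k-1},2KE_{k-1}]$, which contains no window. By
(\ref{eqn:twist}), the phase $\theta^+$ would then vary by more than
$\frac12\log K-1>\ell_i$. In particular it would take the exit phase of a direct
loop. But a deep exit with this phase has the same forward endpoint as that loop,
and so belongs to $W^s$. This proves the claim.

We repeat the argument with the new derived arc, and so on. We get infinitely
many exposed passages which are shared by all the points of $J'$. At each of them
$E$ is monotone along $J'$, so $\int_{J'}|dE|\le2E_*$. On the other hand,
$|dE|\to\infty$ at every point by Lemma \ref{lem:cone}(4). This contradicts
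Fatou's lemma.
\end{proof}

\begin{cor}\label{cor:loop}
In a system of order $n$, let $V$ be a nonempty open set of unit vectors over the
hyperbolic part which misses the islands. Then a transverse loop passes through
$V$.
\end{cor}

\begin{proof}
Some vector of $V$ has a deep passage in its past. Otherwise $V$ would follow the
auxiliary flow backward forever, and the unstable manifolds of the necks are
dense for that flow. Going back further if necessary, we reach an exposed
passage. Apply Lemma \ref{lem:growth} to a short arc of constant level at its
exit. We find that $V$ meets $W^s$. By reversibility, $V$ also meets $W^u$. So a
short arc of exits of level $0$ is carried into $V$. By Lemma \ref{lem:growth}
this arc contains the beginning of a loop, and the loop is transverse by Lemma
\ref{lem:cone}(1).
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
Consider a system of order $n-1$ and an open set $V$ as in Corollary
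\ref{cor:loop}. The system extends to a system of order $n$ in which an island of
index $n$ meets $V$. The number $E_n$ can be taken arbitrarily small, and
$\psi_n$ arbitrarily $C^\infty$-close to the identity. The earlier islands do not
change.
\end{prop}

\begin{proof}
{\it Step 1. Choice of a loop.} Suppose that one transverse loop ends at the neck
where another one starts, with the same sign. Near the first loop, $W^u$ meets
the entries in a graph $\theta^-(E)$. As $E\to0^+$ we have $T\to\infty$ and
$T'\to-\infty$. So the corresponding curve of exits spirals towards $\{E=0\}$,
and it crosses infinitely often the arc of $W^s$ given by the second loop. The
two loops can thus be glued through a passage of arbitrarily small positive
level. If their coefficients are $(\alpha_i,b_i,\alpha_i')$, eliminating the
middle level from (\ref{eqn:coef}) shows that the glued loop is transverse, with
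coefficients tending to $(\alpha_1,0,\alpha_2')$.

By (P2), the loop $L_*$ is not affected by the earlier $\psi_j$. Glue together,
in this order, a direct loop, $L_*$, a direct loop, a transverse loop through
$V$, and a direct loop. We choose the direct loops so that the result $\Lambda$
starts on $\Gamma_3$ with the final sign of $L_2$ and ends on $\Gamma_1$ with the
initial sign of $L_1$. We can arrange that:
\begin{itemize}
\item $\Lambda$ passes through $V$, and its coefficients $(\alpha,b_n,\alpha')$
are at most $10^{-4}$ in absolute value;
\item $\Lambda$ follows a great circle of $\cD$ between two consecutive deep
passages whose levels are less than $E_{n-1}/10$.
\end{itemize}
Put $b=|b_n|$ and $\sigma=-{\rm sign}\,b_n$.

\vspace{2mm}
{\it Step 2. Creation of a resonance.} Take $E_n$ much smaller than the absolute
values of the intermediate levels of $\Lambda$. Near each of $L_1$, $L_2$ and
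$\Lambda$ there is a unique segment with both end levels equal to $E_n$. Choose
the values $\tau$ of the three windows at level $E_n$ so that these segments join
up into a periodic orbit. Then (P1) holds. In (\ref{eqn:window}) take
$$C_1=\sqrt2+b-\alpha',\qquad C_3=\sqrt2+b-\alpha,\qquad C'_1=C'_3=0,$$
and take $C_2$ close to $\sqrt2$ and $C'_2$ close to $0$.

Let $(E_n,\theta^-_n)$ be the entry of the periodic orbit at the window on
$\Gamma_1$. Let $f$ be the return map to this entry, in the coordinates
$$x=\frac{E-E_n}w,\qquad y=(b-\alpha')x-\frac{\theta^--\theta_n^-}w .$$
The maps defined by the three segments do not depend on $E_n$. After rescaling by
$w$, they converge as $E_n\to0$, with all derivatives on compact sets, to the
linear maps (\ref{eqn:coef}) of the three loops.

Let $x_0,\dots,x_4$ be the rescaled levels at five consecutive passages through
the new windows, with $x_1=x$. For $C_2=\sqrt2$ and $C_2'=0$, the limit equations
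are $y=b(x_1-\sigma x_0)$ and
\begin{align*}
b_nx_0+x_2&=-(\sqrt2+b)x_1-x_1^3,\\
x_1+x_3&=-\sqrt2\,x_2-x_2^3,\\
x_2+b_nx_4&=-(\sqrt2+b)x_3-x_3^3 .
\end{align*}
In terms of $(X_0,\dots,X_4)=(\sigma x_0,x_1,-x_2/\sqrt2,x_3,\sigma x_4)$ they
become
\begin{align*}
\sqrt2(X_2-X_1)&=b(X_1-X_0)+X_1^3,\\
\sqrt2(X_3-X_2)&=\sqrt2(X_2-X_1)+4X_2^3,\\
b(X_4-X_3)&=\sqrt2(X_3-X_2)+X_3^3 .
\end{align*}
Thus $f$ converges to $\sigma\Phi$, where $\Phi$ is the map (\ref{eqn:model}).

The trace of $Df(0)$ is an affine function of $C_2$, whose slope has a nonzero
limit. So some $C_2=\sqrt2+o(1)$ makes it equal to $2\sigma$. Likewise the left
side of (\ref{eqn:res}) is an affine function of $C_2'$, whose slope has a
nonzero limit. If $\sigma=1$, we make it vanish with some $C_2'=o(1)$.

By Lemma \ref{lem:chain}, a chain of index $n$ follows $L_1$ and $L_2$, up to
reversal, with $|x_1|,|x_2|,|x_3|\le2$. So it starts in a disc $\cB$ of the
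$(x,y)$-plane which does not depend on $E_n$. For small $E_n$ it is therefore
preceded and followed by segments close to $\Lambda$, which join passages through
the new windows. These are the long segments of index $n$. They sweep an area
$O(w^2)$ of deep exits, and the new special passages occupy an area $O(w)$. This
gives (P5). We now fix $E_n$ so small that Proposition \ref{prop:eye} applies to
$f$ on $\cB$ and that the periodic orbit meets $V$.

\vspace{2mm}
{\it Step 3. Creation of an island.} Let $\tilde f$ and $I$ be given by
Proposition \ref{prop:eye}. Transport $\tilde f\circ f^{-1}$ backward along the
periodic orbit to the great circle chosen in Step 1. This defines $\psi_n$, which
is as close to the identity and has as small a support as we wish. No geodesic
contains two opposite vectors, so the periodic orbit meets this support once per
period and misses its reversal. Inserting $\psi_n$ therefore replaces $f$ by
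$\tilde f$.

Every orbit through the support of $\psi_n$ has just made a chain of index $n$,
so (P2) holds. The deep passages on either side of this support have levels less
than $E_{n-1}/10$, and so do the new windows. Hence no modification of index $n$
touches an earlier excursion, and the support of $\psi_n$ is disjoint from the
earlier ones. The earlier conditions therefore persist. The orbit of $I$ is the
new island. It meets $V$, and Proposition \ref{prop:eye}(1) gives (P3).

It remains to check (P4), and by reversibility we may consider a piece which runs
in the direction of $\Lambda$. Take a vector with $|d\theta^+|\geq0.004|dE|$ at
its initial exit. After the first long segment we have $|dx_0|\le0.03|dx_1|$, so
its slope lies in $[b/2,3b/2]$. By Proposition \ref{prop:eye}(2), its slope at
the final entry lies in $[-b,3b]$. Hence $|d\theta^-|\le0.004|dE'|$ there.

It follows that the piece is transverse. Let $(\hat\alpha,\hat b,\hat\alpha')$ be
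its coefficients, and put $q=d\theta^+/dE$. The map
$$q\longmapsto\frac{d\theta^-}{dE'}=-\hat\alpha'-\frac{\hat b^2}{q-\hat\alpha}$$
sends $\{|q|\geq0.004\}$ into $[-0.004,0.004]$. So
$|\hat\alpha|,|\hat\alpha'|\le0.004$ and $|\hat b|\le0.008$. The image interval
has length at least $\hat b^2/0.008$, so Proposition \ref{prop:eye}(3) gives
$\hat b\to0$ along an infinite excursion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The model is a system of order $0$. Let $(V_n)$ be a countable base of open sets
of unit vectors over the interior of the hyperbolic part. At step $n$ we apply
Proposition \ref{prop:step} to $V_n$ if it misses the existing islands, and to
any other admissible open set otherwise. We take the $\psi_n$ so small that their
infinite product is smooth and belongs to $\mathcal U$. Propositions
\ref{prop:abel} and \ref{prop:funk} realize all the windows and this product
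simultaneously, by one smooth Riemannian metric on $M$.

Every island survives for this metric, and every $V_n$ meets an island. So the
regular vectors are dense over the hyperbolic part. By invariance, they are dense
among all the vectors whose geodesics reach that part. Apart from a nowhere dense
set, the remaining geodesics are those trapped in a bulb with $|c|>1$. In the
first three bulbs, functions of $c$ supported in $|c|>1$ are first integrals. In
the fourth bulb, a trapped geodesic which crosses $\partial D$ has the same value
of $c$ at each crossing, by Proposition \ref{prop:funk}(1). A geodesic which
misses $D$ is a fiber of a circle bundle, by Proposition \ref{prop:funk}(2). Bump
functions of $c$, or on the base of this bundle, again give smooth first
integrals. Thus the regular vectors are dense in $SM$, and the flow is integrable
by Lemma \ref{lem:baire}.

Let $Z$ be the set of exits of the deep passages which are not special and belong
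to no excursion. By (P5), $Z$ has positive area. Almost every point of $Z$
returns to $Z$, and the mean return time is finite. An orbit segment between two
returns is affected by only finitely many of the modifications, so Lemma
\ref{lem:cone}(3) applies to it. Hence the cone $|d\theta^+|\geq7|dE|$ is
preserved, and $|d\theta^+|$ is at least doubled at each return. The flow
therefore has a positive Lyapunov exponent on a set of positive Liouville
measure. By Pesin's formula \cite{Pes}, its entropy is positive.
\hfill$\square$

\section{Appendix: Realization by Riemannian metrics}

\subsection{Proof of Proposition \ref{prop:abel}}

We add a function $\mu(r)$ to the density $m(r)$ on the outer side of the neck,
and we subtract it on the side of the bulb. A geodesic with $E<0$ runs through
both sides, so the two contributions cancel. For $c>1$, the function $T$ changes
by
$$h(c)=2\int_c^\infty\frac{c\,\mu(r)\,dr}{r\sqrt{r^2-c^2}} .$$
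This is Abel's equation. Regard $h_n$ as a function of $c$, and put
$g_n(u)=h_n(\sqrt u)/\sqrt u$. The solution for $h=h_n$ is
$$\mu_n(r)=-\frac{r^2}\pi\int_{r^2}^\infty\frac{g_n'(u)\,du}{\sqrt{u-r^2}} .$$

Let $1+t_n$ be the value of $c$ at level $E_n$, and write $r=1+t$. The function
$\mu_n$ vanishes for $t>(1+\eta)t_n$. The support of $g_n$ has length
$O(\eta t_n)$, so (\ref{eqn:hn}) and (\ref{eqn:symbol}) give
$$|t^k\mu_n^{(k)}|\le B_k\,\eta^{1/2-k}\,m(1+t_n),$$
with $B_k$ independent of $n$ and $\eta$. Since the $t_n$ decrease
geometrically, the sum of the $m(1+t_n)$ over $t_n\geq t/2$ is $O(m(1+t))$. So
for small $\eta$ the function $\mu=\sum\mu_n$ satisfies $|\mu|\le m/2$, and all
the derivatives $(t\partial_t)^k(\mu/m)$ are bounded.

Let $x$ be the old signed distance to the neck, positive on the outer side, so
that $t=e^{-1/|x|}$. The new arclength is
$\tilde x=x-\int_{r(x)}^\infty\mu$, and it equals $x$ away from the neck. We have
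$d\tilde x/dx=1\pm\mu/m\in[1/2,3/2]$. Since $\partial_x=\pm x^{-2}t\partial_t$,
the higher derivatives of $\tilde x$ grow at most like powers of $1/|x|$.
Consequently all the derivatives of $t$ with respect to $\tilde x$ tend to $0$ at
the neck. Thus $d\tilde x^2+r^2d\theta^2$ is a smooth metric.
\hfill$\square$

\subsection{Proof of Proposition \ref{prop:funk}}

We use the following form of the Nash--Moser theorem
\cite[Theorem III.1.1.3]{Ham}. If a smooth tame map between open sets of tame
Fr\'echet spaces has a smooth tame family of right inverses for its derivative,
then it has a smooth tame local right inverse.

Since $D$ is disjoint from $-D$, there is a smooth function $\chi$ on $S^2$ which
vanishes near $D$ and satisfies $\chi(z)+\chi(-z)=1$. We consider the round
metric multiplied by $e^{2\rho}$, where $\rho=\chi u$ and $u$ is small.

\vspace{2mm}
{\it Step 1. A function on the space of great circles.} Let $C_\nu$ be the great
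circle with pole $\nu$. A nearby closed curve $\gamma$ can be written as
$x\mapsto(x+y(x)\nu)/\sqrt{1+y(x)^2}$ with $x\in C_\nu$. Choose smooth weights
$\zeta_\nu=\zeta_{-\nu}\geq0$ on $C_\nu$, not identically zero and depending
smoothly on $\nu$. For $\nu$ near $\nu_*$, we require $\zeta_\nu$ to be supported
in a short arc in the interior of $D$. Impose the constraint
$$G(\gamma,\nu):=\int_{C_\nu}\zeta_\nu(x)\,y(x)\,x\,ds=0\in\nu^\perp .$$
The Hessian of the round length at $y=0$ is $\int(y'^2-y^2)$. Its kernel consists
of the linear functions, and the constraint defines a complement of this kernel.
So for small $u$ the length has a unique constrained critical curve $\gamma_\nu$
near $C_\nu$. It solves the geodesic equation with a forcing term
$\zeta_\nu(x)\langle a,x\rangle$, where $a=a_\nu\in\nu^\perp$ is the Lagrange
multiplier. The curves $\gamma_\nu$ and $\gamma_{-\nu}$ differ only by their
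orientation. The tangent lifts of the $\gamma_\nu$ fiber the unit tangent bundle,
since they are close to those of the great circles.

Let $\cL(u)(\nu)$ be the length of $\gamma_\nu$ minus $2\pi$. It is an even
function of $\nu$. The curves are obtained by solving an ordinary differential
equation and applying the finite-dimensional implicit function theorem, with
$\nu$ as a parameter. Hence they, and $\cL$, depend on $u$ in a smooth tame way
\cite[Part II]{Ham}. Since $\gamma_\nu$ is critical,
\begin{gather}
D\cL(u)\dot u=\cF(\chi\dot u),\qquad
\cF f(\nu)=\int_{\gamma_\nu}f\,e^\rho ds,\label{eqn:DL}\\
d_\nu\cL(u)=-\langle a_\nu,\partial_\nu G(\gamma_\nu,\nu)\rangle .
\label{eqn:dL}
\end{gather}
At $\gamma=C_\nu$, the map $-\partial_\nu G$ is the positive definite matrix
$\int\zeta_\nu\,x\otimes x\,ds$. So if $d_\nu\cL(u)=0$, then $a_\nu=0$ and
$\gamma_\nu$ is a closed geodesic.

\vspace{2mm}
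{\it Step 2. Every small even function is of the form $\cL(u)$.} Write
$\gamma_\nu=\{\Theta(\cdot,\nu)=0\}$, where $\Theta(z,\nu)$ is odd in $\nu$ and
close to $\langle z,\nu\rangle$. Then $\cF f=\int fW\delta(\Theta)\,dz$ with
$W=e^\rho|\nabla_z\Theta|$. Let $\cF^*$ be the adjoint, and consider
$\cF\chi\cF^*$ on even functions.

For a unit vector $v\perp\nu$ and $t\in[0,\pi]$, put $\nu'=\nu\cos t+v\sin t$.
Since $\Theta$ is odd, we have
$$\Theta(z,\nu')=\Theta(z,\nu)\cos t+\Psi(z,\nu,v,t)\sin t,$$
with $\Psi$ smooth and close to $\langle z,v\rangle$. As
$d\nu'=\sin t\,dt\,dv$, we get $\cF\chi\cF^*=N_k$, where
\begin{align*}
N_kg(\nu)&=\int\!\!\int_0^\pi k(\nu,v,t)\,g(\nu')\,dt\,dv,\\
k(\nu,v,t)&=\int\chi(z)\,W(z,\nu)\,W(z,\nu')\,
\delta(\Theta(z,\nu))\,\delta(\Psi)\,dz .
\end{align*}
The last integral is a sum over two transverse intersection points, close to
$\pm\nu\times v$. So $k$ is smooth and depends on $u$ in a smooth tame way. For
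$u=0$ it equals $\chi(\nu\times v)+\chi(-\nu\times v)=1$.

For any smooth $k$, the operator $N_k$ has kernel $k/\sin t$. It is therefore the
sum of a classical pseudodifferential operator of order $-1$ and of another such
operator composed with the antipodal map. So it is bounded from $L^2$ to $H^1$.
By the closed graph theorem, its norm is at most $B\|k\|_{C^l}$ for some $B$ and
$l$. We always restrict $N_k$ to even functions and take the even part of the
result.

The operator $N_1$ multiplies the spherical harmonics of even degree $j$ by
$2\pi^2\mathsf P_j(0)^2\asymp1/(j+1)$, where $\mathsf P_j$ is the Legendre
polynomial. So $N_k$ is an isomorphism from even $L^2$ onto even $H^1$ when $k$
is $C^l$-close to $1$. The construction is equivariant under rotations. Hence
$N_k^{-1}$ preserves smoothness, and $YN_k=N_kY+N_{Yk}$ for every infinitesimal
rotation $Y$. Applying this identity repeatedly to $N_kg=h$, we obtain
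$$\|g\|_{H^s}\le B_s\Big(\|h\|_{H^{s+1}}
+\sum_{j=1}^s\|k\|_{C^{l+j}}\|g\|_{H^{s-j}}\Big).$$
Interpolation and induction on $s$ give
$\|g\|_{H^s}\le B'_s(\|h\|_{H^{s+1}}+\|k\|_{C^{l+s}}\|h\|_{H^1})$. Thus the
family $N_k^{-1}$ is tame, and hence smooth tame \cite[Theorem II.3.1.1]{Ham}. By
(\ref{eqn:DL}), $\cF^*N_k^{-1}$ is a smooth tame right inverse of $D\cL(u)$. The
Nash--Moser theorem now solves $\cL(u)=h$, with $u$ small, for every small even
$h$.

\vspace{2mm}
{\it Step 3. Choice of $h$.} Let $\nu$ lie in a small disc $\cD'$ around $\nu_*$,
disjoint from $-\cD'$. The forcing takes place on an arc in $D$, where the metric
is round. On this arc, the forced equation and the constraint determine the curve
in terms of $(\nu,a)$ alone, independently of $u$. Let $\nu_-(\nu,a)$ and
$\nu_+(\nu,a)$ be the great circles which it follows before and after the
forcing. Put $\varpi=-\langle a,\partial_\nu G\rangle\in T^*_\nu S^2$.

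Because $\int\zeta_\nu\,x\otimes x\,ds$ is invertible, both $(\nu,\varpi)$ and
$(\nu_-,\nu_+)$ are coordinates near $a=0$. The zero section corresponds to the
diagonal. Let $\lambda$ be the length of the forced arc between two fixed
transversals. The first variation formula gives
$d\lambda=\vartheta_+-\vartheta_-+\varpi$, where $\vartheta_\pm$ are the pullbacks
of the Liouville form by the unit tangent vectors at the two ends. Hence
$d\varpi=\nu_-^*\omega-\nu_+^*\omega$, where $\omega$ is the area form on the
space of great circles.

Let $\cD$ be a smaller disc, and let $\psi$ be an area-preserving map close to
the identity and supported in $\cD$. The graph $\{\nu_-=\psi(\nu_+)\}$ is then the
graph of a small closed $1$-form with compact support in $\cD'$. This form equals
$dh_0$, where $h_0$ has compact support in $\cD'$. Solve
$\cL(u)(\nu)=h_0(\nu)+h_0(-\nu)$.

By (\ref{eqn:dL}), for $\nu\in\cD'$ the curve $\gamma_\nu$ leaves $D$ along
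$\nu_+$, is a geodesic outside $D$, and comes back along $\nu_-=\psi(\nu_+)$. For
$-\nu\in\cD'$ we get the reversed statement. Every other $\gamma_\nu$ is a closed
geodesic. It is close to a great circle, and the metric is round near $D$, so it
meets $D$ in at most one arc. Since the lifts of the $\gamma_\nu$ fiber the unit
tangent bundle, both assertions follow.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AMN} L. Ambrozio, F. C. Marques and A. Neves, {\it Riemannian metrics on
the sphere with Zoll families of minimal hypersurfaces}, arXiv:2112.01448.

\bibitem{AA} S. Aubry and G. Abramovici, {\it Chaotic trajectories in the
standard map. The concept of anti-integrability}, Physica D {\bf 43} (1990),
199--219.

\bibitem{BerT} P. Berger and D. Turaev, {\it On Herman's positive entropy
conjecture}, Adv. Math. {\bf 349} (2019), 1234--1288.

\bibitem{Besse} A. L. Besse, {\it Manifolds all of whose geodesics are closed},
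Springer, 1978.

\bibitem{BJ} A. V. Bolsinov and B. Jovanovi\'c, {\it Integrable geodesic flows on
Riemannian manifolds: construction and obstructions}, in: Contemporary geometry
and related topics, World Scientific, 2004, 57--103.

\bibitem{BMMT} A. Bolsinov, V. Matveev, E. Miranda and S. Tabachnikov, {\it Open
problems, questions, and challenges in finite-dimensional integrable systems},
arXiv:1804.03737.

\bibitem{BT} A. V. Bolsinov and I. A. Taimanov, {\it Integrable geodesic flows
with positive topological entropy}, Invent. Math. {\bf 140} (2000), 639--650.

\bibitem{BG} K. Burns and M. Gerber, {\it Real analytic Bernoulli geodesic flows
on $S^2$}, Ergodic Theory Dynam. Systems {\bf 9} (1989), 27--45.

\bibitem{BM} K. Burns and V. S. Matveev, {\it Open problems and questions about
geodesics}, arXiv:1308.5417.

\bibitem{Buser} P. Buser, {\it Geometry and spectra of compact Riemann surfaces},
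Birkh\"auser, 1992.

\bibitem{But} L. Butler, {\it A new class of homogeneous manifolds with
Liouville-integrable geodesic flows}, C. R. Math. Acad. Sci. Soc. R. Can.
{\bf 21} (1999), 127--131.

\bibitem{Don} V. J. Donnay, {\it Geodesic flow on the two-sphere. I. Positive
measure entropy}, Ergodic Theory Dynam. Systems {\bf 8} (1988), 531--553.

\bibitem{Gui} V. Guillemin, {\it The Radon transform on Zoll surfaces}, Adv.
Math. {\bf 22} (1976), 85--119.

\bibitem{Ham} R. S. Hamilton, {\it The inverse function theorem of Nash and
Moser}, Bull. Amer. Math. Soc. {\bf 7} (1982), 65--222.

\bibitem{KH} A. Katok and B. Hasselblatt, {\it Introduction to the modern theory
of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Kol} V. N. Kolokoltsov, {\it Geodesic flows on two-dimensional manifolds
with an additional first integral that is polynomial in the velocities}, Math.
USSR-Izv. {\bf 21} (1983), 291--306.

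\bibitem{Kozlov} V. V. Kozlov, {\it Topological obstructions to the integrability
of natural mechanical systems}, Soviet Math. Dokl. {\bf 20} (1979), 1413--1415.

\bibitem{LLZ} F. Liu, X. Liu and X. Zhang, {\it Analytic Liouville integrable
geodesic flow has zero entropy}, arXiv:2610.16640.

\bibitem{Liv} C. Liverani, {\it Birth of an elliptic island in a chaotic sea},
Math. Phys. Electron. J. {\bf 10} (2004).

\bibitem{MZ} E. Miranda and N. T. Zung, {\it Equivariant normal form for
nondegenerate singular orbits of integrable Hamiltonian systems}, Ann. Sci.
\'Ecole Norm. Sup. {\bf 37} (2004), 819--839.

\bibitem{Pat} G. P. Paternain, {\it On the topology of manifolds with completely
integrable geodesic flows}, Ergodic Theory Dynam. Systems {\bf 12} (1992),
109--121.

\bibitem{Pes} Ya. B. Pesin, {\it Characteristic Lyapunov exponents and smooth
ergodic theory}, Russian Math. Surveys {\bf 32} (1977), no. 4, 55--114.

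\bibitem{PLE} {\it Positive Liouville entropy near the round two-sphere},
preprint, arXiv:2612.10547.

\bibitem{Prz} F. Przytycki, {\it Examples of conservative diffeomorphisms of the
two-dimensional torus with coexistence of elliptic and stochastic behaviour},
Ergodic Theory Dynam. Systems {\bf 2} (1982), 439--463.

\bibitem{Tai} I. A. Taimanov, {\it Topological obstructions to integrability of
geodesic flows on non-simply-connected manifolds}, Math. USSR-Izv. {\bf 30}
(1988), 403--409.

\end{thebibliography}

\end{document}
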